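\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Dispersive estimates for large time-dependent potentials]
{Dispersive estimates for the three-dimensional Schr\"odinger equation with large time-dependent potentials}
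\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the smallness assumption from the dispersive estimate of Rodnianski and Schlag for time-dependent potentials in $\R^3$. For potentials of any size, the $L^1\to L^\infty$ bound with the free rate is equivalent to local decay faster than $t^{-1/2}$. In particular, it holds on the continuous subspace of a time-periodic potential that decays like $|x|^{-2-\varepsilon}$ and is regular at threshold. In contrast, the wave operators of such a potential are unbounded in $L^p$ for every $p\neq2$, unless the potential is static.
\end{abstract}

\maketitle

\section{Introduction and main results}

A quantum particle that interacts with a localised, externally driven system, such as an atom in a laser field, is described by the equation
\begin{equation}\label{eq:S}
\ii\partial_tu=(H_0+V(t,x))u\,,\qquad H_0=-\Delta\,,\quad x\in\R^3,
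\end{equation}
with $V$ real. Its propagator $U(t,s)$ is unitary, but the energy is not conserved: the source may accelerate the particle, or slow it down and retain it. A basic question, in particular for non-linear applications, is whether the states that escape still spread like free waves:
\begin{equation}\label{eq:disp}
\|U(t,s)P(s)f\|_\infty\leqslant C\,|t-s|^{-3/2}\|f\|_1\,,\qquad t\neq s\,.
\end{equation}
Here $P(s)$ is the projection that removes the bound states.

For static potentials that are regular at zero energy, \eqref{eq:disp} was proved by Journ\'e, Soffer, and Sogge \cite{JSS}. Goldberg \cite{G06} reached the decay $|x|^{-2-\varepsilon}$, and Beceanu and Goldberg \cite{BG}, in the absence of embedded resonances, the scale-invariant class $\cK_0$. This is the closure of the bounded, compactly supported functions in the space $\cK$ with norm
\[
\|h\|_{\cK}:=\sup_{y\in\R^3}\int_{\R^3}\frac{|h(x)|}{4\pi|x-y|}\,\ud x\,.
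\]
A second route to \eqref{eq:disp}, opened by Yajima \cite{Y95}, is the $L^p$-boundedness of the wave operators; see \cite{Y16,CMY} for later developments.

Much less is known when $V$ depends on time. Let $\cR$ be the space of potentials
\[
W(t,x)=\int_\R e^{-\ii\sigma t}\,\nu_x(\ud\sigma)\,,\qquad [W](x):=|\nu_x|(\R)\,,\qquad \|W\|_{\cR}:=\|[W]\|_{\cK}<\infty\,,
\]
where $\nu_x$ is a complex measure depending measurably on $x$. Rodnianski and Schlag \cite{RS} proved \eqref{eq:disp} for potentials that are \emph{small} in $\cR$ and in $L^\infty_tL^{3/2}_x$. For large time-periodic potentials one has asymptotic completeness \cite{Y77}, the weighted $L^2$ expansions of Galtbayar, Jensen, and Yajima \cite{GJY}, and Goldberg's Strichartz estimates \cite{G09}. Pointwise decay for large potentials is known for charge transfer models \cite{RSS,Cai}, where each scatterer is static in its own frame. It is also known at high frequency for potentials that vary more and more slowly as $t\to\infty$, by the work of Soffer and Wu \cite{SW}. To our knowledge, \eqref{eq:disp} has remained open even for a large potential $V_0(x)+V_1(x)\cos t$ with $V_0,V_1\in C_0^\infty$.

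In this work we allow potentials of any size, under the following assumption.

\medskip\noindent\textbf{Assumption (A).} $V=V_1+V_2$, where $V_1$ and $V_2$ are real, $V_1\in\cR$ with $[V_1]\in\cK_0$, and
\[
|V_2(t,x)|+|\partial_tV_2(t,x)|\leqslant C\,w(x)^2,\qquad w(x):=\la x\ra^{-\gamma},\quad\gamma>\tfrac32\,.
\]

No recurrence in time is required of $V_2$. To allow for bound states, we fix a finite, possibly empty, orthonormal family of solutions $\psi_1,\dots,\psi_J$ of \eqref{eq:S} such that
\begin{equation}\label{eq:psi}
\sup_{t\in\R}\big(\|\psi_j(t)\|_1+\|\psi_j(t)\|_\infty\big)<\infty\,.
\end{equation}
We denote by $\Pi(t)$ the orthogonal projection onto their span at time $t$, and set $P(t):=1-\Pi(t)$. Our main result is the following.

\begin{thm}\label{thm:main}
Under {\rm(A)} and \eqref{eq:psi}, the following are equivalent.
\begin{itemize}
\item[(a)] The dispersive estimate \eqref{eq:disp} holds.
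\item[(b)] $\|U(t,0)P(0)f\|_{L^q(\R_t;L^r)}\leqslant C\|f\|_2$ for one pair with $\frac2q+\frac3r=\frac32$, $3<r\leqslant6$.
\item[(c)] $\|w\,U(t,0)P(0)f\|_{L^2(\R_t;L^2)}\leqslant C\|f\|_2$.
\item[(d)] $\sup_s\|w\,U(s+t,s)P(s)\,w\|_{L^2\to L^2}=o(t^{-1/2})$ as $t\to+\infty$.
\end{itemize}
Whether or not they hold, $\|U(t,s)\|_{L^1\to L^\infty}\leqslant C(1+|t-s|^{-3/2})$.
\end{thm}

\begin{rem}
One cannot allow $r<3$ in (b), nor $O(t^{-1/2})$ in (d). For a static $V\in C_0^\infty$ with a resonance but no eigenvalue at zero, the local decay rate is exactly $t^{-1/2}$ \cite{JK}, so (a) fails. Yet the Strichartz estimates hold for $r<3$, because the wave operators are bounded in $L^p$ for $1<p<3$ \cite{Y16}. The same range appears for point interactions \cite{DMSY}.
\end{rem}

The next two theorems decide when these conditions hold. Let first $V$ be periodic, with the period normalised to $2\pi$. Then $V=\sum_ne^{-\ii nt}V^{(n)}(x)$ and $[V]=\sum_n|V^{(n)}|$. We call $\lambda\in\R$ \emph{singular} if the system
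\begin{equation}\label{eq:sing}
u_n=-(H_0-\lambda-n-\ii0)^{-1}\sum_{m\in\Z}V^{(n-m)}u_m\,,\qquad n\in\Z\,,
\end{equation}
has a non-zero solution with $\sum_n\int[V]\,|u_n|^2<\infty$. In other words, $\lambda$ is an eigenvalue or a resonance of the Floquet Hamiltonian.

\begin{thm}\label{thm:per}
Let $V$ be real and $2\pi$-periodic in $t$.
\begin{itemize}
\item[(i)] If $[V]\in\cK_0$, then \eqref{eq:disp} holds with $P=1$ if and only if no $\lambda\in\R$ is singular.
\item[(ii)] Let $[V]\leqslant C\la x\ra^{-\beta}$ with $\beta>2$, and suppose that $0$ is not singular. Then the eigenvectors of $U(s+2\pi,s)$ span a finite-dimensional space, and \eqref{eq:disp} holds with $P(s)$ the projection onto its orthogonal complement.
\end{itemize}
\end{thm}

The decay hypothesis in (ii) follows from $|V|+|\partial_tV|\leqslant C\la x\ra^{-\beta}$. It thus covers $V_0(x-e\cos t)$, the usual form of the AC-Stark model. For a given $V$, the threshold hypothesis is satisfied by $gV$ for all $g\in\R$ outside a discrete set.

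Next let $V=V_2$, with arbitrary dependence on time. The \emph{hull} of $V$ is the set of all $V_*$ such that, for some sequence $(t_n)$ and every $t$, $V(t+t_n,\cdot)\to V_*(t,\cdot)$ weakly-$*$ in $L^\infty$. A \emph{trapped state} of $V_*$ is a function $u\neq0$, with $wu$ bounded and continuous in $L^2$, such that
\[
u(t)=-\ii\int_{-\infty}^te^{-\ii(t-\tau)H_0}V_*(\tau)u(\tau)\,\ud\tau\,,\qquad t\in\R\,.
\]
After multiplication by $w$, the integral converges absolutely in $L^2$.

\begin{thm}\label{thm:gen}
Let $V$ be real, with $|V|+|\partial_tV|\leqslant Cw^2$.
\begin{itemize}
\item[(i)] Estimate \eqref{eq:disp} holds with $P=1$ if and only if no potential in the hull of $V$ has a trapped state.
\item[(ii)] It does hold if in addition $|\nabla V|\leqslant Cw^2$ and $x\cdot\nabla V\leqslant0$.
\end{itemize}
\end{thm}

One might hope to derive Theorem \ref{thm:per} from $L^p$ bounds for the wave operators $\Omega_\pm:=\text{s-}\lim_{t\to\pm\infty}U(0,t)e^{-\ii tH_0}$, as in the static case. This is impossible.

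\begin{thm}\label{thm:wave}
Let $V$ be real and $2\pi$-periodic, with $[V]\leqslant C\la x\ra^{-\beta}$, $\beta>2$. If $\Omega_+$ or $\Omega_-$ is bounded in $L^p(\R^3)$ for some $p\in[1,\infty]$, $p\neq2$, then $V$ does not depend on $t$.
\end{thm}

For the modified wave operators of long-range scattering, unboundedness for $p\neq2$ was recently shown by Hoshiya and Taira \cite{HT}. Here it is caused by inelastic scattering, and it occurs for arbitrarily small potentials in $C_0^\infty$.

Our use of spherical waves is partly inspired by the work of Dell'Antonio, Michelangeli, Scandone, and Yajima \cite{DMSY} on finitely many point interactions. They write the scattered wave as a sum of spherical waves issuing from the centres, and split the coefficient matrix in two. The first few terms of its multiple scattering series oscillate, but are one-dimensional objects, governed by the length of a path through the centres. The remainder decays fast enough in the energy for its oscillation to be irrelevant. We treat every point of $\R^3$ as a centre that can also change the energy of the wave, and we perform a similar splitting. The path terms are one-dimensional oscillatory integrals of the type estimated in \cite{RS}. The remainder involves the full dynamics only through $wU(t,s)w$. As in \cite{BG}, we reach the critical class by approximating a fixed power of the Born operator.

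The second ingredient is that local decay improves itself. We prove this by a localisation argument of the kind used for matrices with off-diagonal decay \cite{Jaf,Sj}; compare also \cite{MTT} for the wave equation. Two further devices are borrowed. The two-sided Duhamel formula goes back to Ginibre's argument for bounds from $L^1\cap L^2$ to $L^2+L^\infty$ (see \cite{Sch}), and an artificial damping of the bound states was used in \cite{Be}.

Section \ref{sec:prel} collects the preliminaries, and Section \ref{sec:born} treats the path terms. Theorem \ref{thm:main} is proved in Sections \ref{sec:param} and \ref{sec:local}. Theorems \ref{thm:per}, \ref{thm:gen}, and \ref{thm:wave} are proved in Sections \ref{sec:per}, \ref{sec:gen}, and \ref{sec:wave}.

\section{Preliminaries and notation}\label{sec:prel}

Scalar products are anti-linear on the left, and $L^2_\kappa:=\la x\ra^{-\kappa}L^2(\R^3)$. For $\im z\geqslant0$ we take $\im\sqrt z\geqslant0$, continuously up to the real axis. The free resolvent $R_0(z)$ has kernel $e^{\ii\sqrt z|x-y|}/(4\pi|x-y|)$; for real $z$ this is the boundary value from above. We set
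\[
(\sG F)(t):=\ii\int_{-\infty}^te^{-\ii(t-\tau)H_0}F(\tau)\,\ud\tau\,,\qquad \widehat F(z):=\int_\R e^{\ii zt}F(t)\,\ud t\,.
\]
Thus $\widehat{\sG F}(z)=R_0(z)\widehat F(z)$ for $\im z>0$ when $F$ vanishes in the distant past.

We shall use dominated convergence in the following form:
\begin{equation}\label{eq:dom}
0\leqslant h_n\leqslant h\in\cK_0\,,\quad h_n\to0\text{ a.e.}\qquad\Longrightarrow\qquad\|h_n\|_{\cK}\to0\,.
\end{equation}
Indeed, $h_n\leqslant\min(h_n,|b|)+|h-b|$ for any bounded, compactly supported $b$, and on a fixed ball the $\cK$-norm is controlled by the $L^2$-norm.

We need three standard facts about the free dynamics.

\begin{thm}\label{thm:free}~
\begin{itemize}
\item[(i)] Let $a,b\geqslant0$ with $a^2,b^2\in\cK$. The operators $aR_0(z)b$ on $L^2(\R^3)$ and $a\sG b$ on $L^2(\R^4)$ have norm at most $\|a^2\|_{\cK}^{1/2}\|b^2\|_{\cK}^{1/2}$. The maps $f\mapsto ae^{-\ii tH_0}f$, from $L^2(\R^3)$ to $L^2(\R^4)$, and $\sG a$, from $L^2(\R^4)$ to $C_b(\R;L^2)$, have norm at most $C\|a^2\|_{\cK}^{1/2}$.
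\item[(ii)] For $\im z\geqslant0$ the operator $wR_0(z)w$ is compact and norm-continuous, and
\[
\la z\ra^{1/2}\|wR_0(z)w\|+\|w\nabla R_0(z)w\|\leqslant C\,.
\]
\item[(iii)] Let $\kappa>1$, $E\in\R$, $|E|\geqslant\delta>0$, and $F\in L^2_\kappa$. If $\im\la F,R_0(E)F\ra=0$, then
\[
\|R_0(E)F\|_{L^2_{\kappa-1}}+\|\nabla R_0(E)F\|_{L^2_{\kappa-1}}\leqslant C_{\kappa,\delta}\|F\|_{L^2_\kappa}\,.
\]
\end{itemize}
\end{thm}

Part (i) follows from Schur's test and Kato's theory of smooth operators \cite{Kato}. Parts (ii) and (iii) are the limiting absorption principle and the division theorem \cite{Ag,JK}. For $E>0$, the hypothesis in (iii) says that the spatial Fourier transform of $F$ vanishes on the sphere $|\xi|^2=E$. To see that the constant is uniform in $E$, decompose frequency space into cubes of a fixed size depending on $\delta$. On the cubes near the sphere, the latter is a graph with uniformly bounded derivatives, and $\la\xi\ra/(|\xi|+\sqrt E)$ is uniformly bounded with all its derivatives. On the other cubes, and for $E<0$, so is $\la\xi\ra/(|\xi|^2-E)$.

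Under (A), fix $v>0$ with $v^2\in\cK_0$ and $[V_1]+w^2\leqslant Cv^2$. By a solution of \eqref{eq:S} we mean a solution of the Duhamel equation with $u\in C(\R;L^2)$ and $vu\in L^2_{\rm loc}(\R;L^2)$. Split $v$ along the set $\{v\leqslant Mw\}$. By \eqref{eq:dom} and Theorem \ref{thm:free}(i), $v\sG v$ then has small norm on all time intervals of a small fixed length. Solutions therefore exist and are unique, and $\|vu\|_{L^2(I;L^2)}\leqslant C\sup_I\|u\|_2$ on unit intervals $I$. They are limits of solutions for the bounded potentials $V\mathbf 1_{\{v\leqslant Mw\}}$. Hence $U(t,s)$ is unitary and the usual Duhamel formulas hold. We write $\sG_V$ for the operator defined like $\sG$, with $U(t,\tau)$ in place of the free group.

\begin{lem}\label{lem:split}
There is a constant $A_0$ such that, for every $\varepsilon>0$, one has $V=V^\circ+V^\flat$ with real $V^\circ,V^\flat$ satisfying
\[
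[V^\circ]\leqslant[V_1]\,,\qquad\|V^\circ\|_{\cR}\leqslant\varepsilon\,,\qquad|V^\flat|+|\partial_tV^\flat|\leqslant C_\varepsilon w^2,
\]
and $\|\eta V^\flat\|_{\cR}\leqslant A_0\|\eta\|_{H^1(\R)}$ for all functions $\eta=\eta(t)$.
\end{lem}

\begin{proof}
Let $V_1^M$ be obtained from $V_1$ by restricting $\nu_x$ to $|\sigma|\leqslant M$ and $x$ to $\{[V_1]\leqslant Mw^2\}$. It is real. Set $V^\circ:=V_1-V_1^M$ and $V^\flat:=V_1^M+V_2$. The first three bounds hold for large $M$, by \eqref{eq:dom}. The last one follows from $\|\widehat h\|_1\leqslant C\|h\|_{H^1}$, which gives $[\eta V_1^M]\leqslant C\|\eta\|_{H^1}[V_1]$ and $[\eta V_2]\leqslant C\|\eta\|_{H^1}w^2$.
\end{proof}

\section{Representation of the Born terms by spherical waves}\label{sec:born}

Consider a wave that travels along a broken line with sides $r_0,\dots,r_m$, and has energy $\lambda-s_j$ on the $j$-th side. It acquires the factor $e^{\ii\Phi(\lambda)}$, where
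\begin{equation}\label{eq:Phi}
\Phi(\lambda):=\sum_{j=0}^mr_j\sqrt{\lambda-s_j}\,,\qquad r_j>0\,,\quad s_j\in\R\,.
\end{equation}
The next Lemma and part (i) of Proposition \ref{prop:born} are variants of estimates in \cite{RS}. We give short proofs of the forms that we need.

\begin{lem}\label{lem:1d}
Let $R:=\sum_jr_j$. On $t>0$, the distribution $k(t):=\int_\R e^{-\ii t\lambda+\ii\Phi(\lambda)}\ud\lambda$ satisfies $|k(t)|\leqslant C(m+1)R\,t^{-3/2}$, with an absolute constant $C$.
\end{lem}

\begin{proof}
We first show that, for every bounded interval $I$,
\begin{equation}\label{eq:interval}
\Big|\int_Ie^{-\ii t\lambda+\ii\Phi(\lambda)}\,\ud\lambda\Big|\leqslant C(m+1)\big(t^{-1}+Rt^{-3/2}\big)\,.
\end{equation}
The factor $e^{-\im\Phi}$ is monotone with values in $[0,1]$, so we may replace $\Phi$ by $\phi:=\re\Phi$. The points $s_j$ cut $I$ into at most $m+2$ intervals. On each of them $\phi'$ is non-increasing, and by H\"older's inequality
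\[
2\phi'(\lambda)=\sum_{s_j<\lambda}r_j(\lambda-s_j)^{-1/2}\leqslant R^{2/3}\,|4\phi''(\lambda)|^{1/3}.
\]
On the subinterval where $\phi'\geqslant t/2$ we thus have $|\phi''|\geqslant t^3/(4R^2)$. On the remaining subinterval, $\phi'-t$ is monotone and of modulus at least $t/2$. Van der Corput's lemma gives \eqref{eq:interval}.

Let $k_\epsilon$ be the integral defining $k$ with a factor $\zeta(\epsilon\lambda)$ inserted, where $\zeta\in C_0^\infty(\R)$ and $\zeta(0)=1$. If $R\geqslant\sqrt t$, then \eqref{eq:interval} gives the desired bound for $k_\epsilon(t)$. If $R<\sqrt t$, an integration by parts and \eqref{eq:interval} give
\[
t\,k_\epsilon(t)=\sum_j\frac{r_j}2\int_\R\frac{\zeta(\epsilon\lambda)}{\sqrt{\lambda-s_j}}\,e^{-\ii t\lambda+\ii\Phi(\lambda)}\,\ud\lambda+O\big(\epsilon(m+1)t^{-1}\big)\,.
\]
In the $j$-th integral, the region $|\lambda-s_j|\leqslant1/t$ contributes $O(t^{-1/2})$. Outside this region the amplitude has supremum and total variation $O(t^{1/2})$, so by \eqref{eq:interval} the contribution is $O((m+1)t^{-1/2})$. It remains to let $\epsilon\to0$.
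\end{proof}

We call a potential \emph{tame} if it has the form $\int_{-M}^Me^{-\ii\sigma t}b_\sigma(x)\,\ud\sigma$ with $|b_\sigma|\leqslant Mw^2$.

\begin{prop}\label{prop:born}
Let $W_1,\dots,W_m\in\cR$ and $f\in L^1\cap L^2$. Set
\[
u_0(t):=\mathbf 1_{\{t\geqslant s\}}e^{-\ii(t-s)H_0}f\,,\qquad u_j:=\sG W_ju_{j-1}\,,\qquad\Lambda:=\prod_{j=1}^m\|W_j\|_{\cR}\,.
\]
Then the following hold for $t>s$.
\begin{itemize}
\item[(i)] $\|u_m(t)\|_\infty\leqslant C(m+1)^2\Lambda\,(t-s)^{-3/2}\|f\|_1$.
\item[(ii)] If $W'$ is tame with constant $M$, then
\[
\|w\,((\sG W')^3u_m)(t)\|_2\leqslant C_M(m+1)^2\Lambda\,\la t-s\ra^{-3/2}\|f\|_1\,.
\]
\end{itemize}
\end{prop}

\begin{proof}
The hypotheses are invariant under time translations, so let $s=0$. Theorem \ref{thm:free}(i), applied with the weights $[W_j]^{1/2}$, shows that $u_m$ is continuous in $L^2$ for $t\geqslant0$ and that
\begin{equation}\label{eq:L2word}
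\sup_t\|u_m(t)\|_2+\|vu_m\|_{L^2(\R^4)}\leqslant C\Lambda\|f\|_2\,.
\end{equation}
For $\im z>0$ we have $\widehat u_0(z)=-\ii R_0(z)f$ and $\widehat{W_ju}(z,x)=\int\widehat u(z-\sigma,x)\,\nu^j_x(\ud\sigma)$, where $\nu^j_x$ is the measure of $W_j$. By induction,
\begin{equation}\label{eq:rep}
\widehat u_m(z,x)=-\ii\int\frac{e^{\ii\Phi(z)}}{\prod_{j=0}^m4\pi r_j}\,f(y_0)\,\ud y_0\prod_{j=1}^m\nu^j_{y_j}(\ud\sigma_j)\,\ud y_j\,.
\end{equation}
Here $\Phi$ is given by \eqref{eq:Phi} with $y_{m+1}:=x$, $r_j:=|y_{j+1}-y_j|$, and $s_j:=\sum_{i>j}\sigma_i$.

Pair \eqref{eq:rep} with a function $g$, use $|e^{\ii\Phi}|\leqslant1$, and integrate successively in $x,y_m,\dots,y_0$. The integral converges absolutely, and
\begin{equation}\label{eq:abs}
|\la g,\widehat u_m(z)\ra|\leqslant\Lambda\|g\|_{\cK}\|f\|_1\,.
\end{equation}
For $g\in C_0^\infty$ we may therefore let $\im z\downarrow0$ and invert the Fourier transform under the integral sign, in the sense of distributions. By Lemma \ref{lem:1d},
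\[
|\la g,u_m(t)\ra|\leqslant\frac{C(m+1)}{t^{3/2}}\sum_{i=0}^m\int\frac{r_i\,|g(x)|\,|f(y_0)|}{\prod_{j=0}^m4\pi r_j}\prod_{j=1}^m[W_j](y_j)\,\ud y_0\cdots\ud y_m\,\ud x\,.
\]
In the $i$-th term the factor $r_i$ breaks the path in two. Integrate in $y_i,y_{i-1},\dots,y_0$ on one part, and in $y_{i+1},\dots,y_m,x$ on the other. This bounds the term by $\Lambda\|f\|_1\|g\|_1$ and proves (i).

For $t\geqslant1$, (ii) follows from (i), because $w\in L^2$. For the remaining times, note that $\|wg\|_{\cK}\leqslant C\|g\|_2$, so \eqref{eq:abs} gives $\|w\widehat u_m(z)\|_2\leqslant C\Lambda\|f\|_1$. By Theorem \ref{thm:free}(ii),
\[
\|w\,\widehat{\sG W'u}(z)\|_2\leqslant C_M\la z\ra^{-1/2}\sup_{|\sigma|\leqslant M}\|w\widehat u(z-\sigma)\|_2\,.
\]
The transform of $w(\sG W')^3u_m$ is thus bounded in $L^2$ by $C_M\Lambda\la z\ra^{-3/2}\|f\|_1$. This is integrable on the lines $\im z=\epsilon$, uniformly in $\epsilon>0$. Fourier inversion completes the proof.
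\end{proof}

\section{From local decay to $L^1\to L^\infty$ bounds}\label{sec:param}

For large potentials the Born series diverges. We sum only a part of it, chosen so that the error is a localised source in $L^2$, bounded in terms of the $L^1$-norm of the datum.

\begin{prop}\label{prop:transfer}
Assume {\rm(A)} and \eqref{eq:psi}, and let $0\leqslant\alpha\leqslant\frac32$. Suppose that $\|wU(t,s)P(s)w\|\leqslant C\la t-s\ra^{-\alpha}$ for all $t>s$. Then
\[
\|U(t,s)P(s)\|_{L^1\to L^\infty}\leqslant C\big(|t-s|^{-3/2}+\la t-s\ra^{-\alpha}\big)\,,\qquad t\neq s\,.
\]
\end{prop}

\begin{proof}
By taking adjoints we may assume $s<t$. Fix $f,g\in L^1\cap L^2$ with $\|f\|_1=\|g\|_1=1$. All constants below are independent of $s,t,f,g$.

\emph{Step 1: splitting of the potential.} Let $\eta(\tau)$ be the piecewise linear function of $\operatorname{dist}(\tau,\{s,t\})$ that equals $1$ at distance $\leqslant1$ and $0$ at distance $\geqslant2$. Its $H^1$- and $L^1$-norms are uniformly bounded. By Lemma \ref{lem:split}, $\|\eta V^\flat\|_{\cR}\leqslant A$ with $A$ independent of $\varepsilon$. Fix $\varepsilon$ such that
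\begin{equation}\label{eq:eps}
(A+2\varepsilon)^4-A^4\leqslant\tfrac12\,,
\end{equation}
and set $W:=V^\circ+\eta V^\flat$ and $Z:=V-W=(1-\eta)V^\flat$.

Write $\eta V^\flat=\int e^{-\ii\sigma\tau}b_\sigma\,\ud\sigma$. The $L^1$- and $H^1$-norms of $\eta V^\flat(\cdot,x)$ are $O(w(x)^2)$. Hence $|b_\sigma|\leqslant Cw^2$ and $\int_{|\sigma|>M}|b_\sigma|\,\ud\sigma\leqslant CM^{-1/2}w^2$. Let $W'$ be the part of $\eta V^\flat$ with $|\sigma|\leqslant M$. For a large fixed $M$ we obtain
\[
W=W'+W'',\qquad W'\text{ tame},\qquad\|W'\|_{\cR}\leqslant A\,,\qquad\|W''\|_{\cR}\leqslant2\varepsilon\,.
\]

\emph{Step 2: approximate solutions.} Let $\sT:=\sG W$ and $\sT':=\sG W'$. With $u_0$ as in Proposition \ref{prop:born}, define
\[
h:=\sum_{k\geqslant0}(\sT^4-\sT'^4)^ku_0\,,\qquad u:=(1-\sT+\sT^2-\sT^3)h\,,\qquad F:=W'\sT'^3h\,.
\]
The operator $\sT^4-\sT'^4$ is a sum of fifteen products of four factors $\sG W'$ or $\sG W''$. By \eqref{eq:eps}, the $k$-th term of $h$ is a sum of Born terms of order $4k$ whose weights $\Lambda$ add up to at most $2^{-k}$. The series therefore converges in the norms of \eqref{eq:L2word} and of Proposition \ref{prop:born}. Moreover,
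\[
(1+\sT)u=(1-\sT^4)h=u_0-\sT'^4h=u_0-\sG F\,.
\]
This means that $u(s)=f$ and that, for $\tau>s$,
\[
\ii\partial_\tau u=(H_0+V)u+\Psi\,,\qquad\Psi:=F-Zu\,.
\]
Since $|Z|\leqslant Cw^2$ and $Z=0$ for $|\tau-s|\leqslant1$, Proposition \ref{prop:born} gives
\begin{equation}\label{eq:uPsi}
\|u(\tau)\|_\infty\leqslant C(\tau-s)^{-3/2},\qquad\|w^{-1}\Psi(\tau)\|_2\leqslant C\la\tau-s\ra^{-3/2}.
\end{equation}

Now repeat the construction backwards from time $t$, with datum $g$ and with $\sG^*$ in place of $\sG$. This produces $\widetilde u$ and $\widetilde\Psi$. By time reversal and complex conjugation, they satisfy \eqref{eq:uPsi} with $t-\tau$ in place of $\tau-s$. Duhamel's formula gives
\begin{align}
U(\tau,s)f&=u(\tau)+\ii\int_s^\tau U(\tau,\tau')\Psi(\tau')\,\ud\tau',\label{eq:fw}\\
U(\tau',t)g&=\widetilde u(\tau')-\ii\int_{\tau'}^tU(\tau',\tau)\widetilde\Psi(\tau)\,\ud\tau\,.\label{eq:bw}
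\end{align}
Take $\tau=t$ in \eqref{eq:fw}, pair with $g$, and insert \eqref{eq:bw}:
\begin{equation}\label{eq:three}
\begin{split}
\la g,U(t,s)f\ra={}&\la g,u(t)\ra+\ii\int_s^t\la\widetilde u,\Psi\ra\,\ud\tau\\
&-\iint_{s<\tau'<\tau<t}\la\widetilde\Psi(\tau),U(\tau,\tau')\Psi(\tau')\ra\,\ud\tau'\ud\tau\,.
\end{split}
\end{equation}

\emph{Step 3: the explicit terms.} The first term in \eqref{eq:three} is $O((t-s)^{-3/2})$ by \eqref{eq:uPsi}. So is $\int\la\widetilde u,Zu\ra\,\ud\tau$, because $\|Z(\tau)\|_1\leqslant C$ and $Z$ vanishes within distance $1$ of $s$ and of $t$.

In $\int\la\widetilde u,F\ra\,\ud\tau$ we expand both series and move all operators to the right. A term $\sG^*W_1\cdots\sG^*W_k\widetilde u_0$ of $\widetilde u$ contributes
\[
-\ii\,\big\la g,(\sG\overline{W_k}\cdots\sG\overline{W_1}\,\sG F)(t)\big\ra\,.
\]
As $\sG F=\sT'^4h$, we obtain a series of Born terms whose total weight decreases geometrically with the order. By Proposition \ref{prop:born}(i), its sum is $O((t-s)^{-3/2})$.

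\emph{Step 4: the remainder.} In the last term of \eqref{eq:three} write
\[
U(\tau,\tau')=U(\tau,\tau')P(\tau')+\sum_j|\psi_j(\tau)\ra\la\psi_j(\tau')|\,.
\]
By \eqref{eq:uPsi} and the hypothesis, the first summand contributes $O(\la t-s\ra^{-\alpha})$.

For $\psi=\psi_j$, set $e(\tau):=\la\psi(\tau),u(\tau)\ra$. Pairing \eqref{eq:fw} and \eqref{eq:bw} with $\psi$ gives
\begin{align*}
\ii\int_s^\tau\la\psi,\Psi\ra\,\ud\tau'&=\la\psi(s),f\ra-e(\tau)\,,\\
\ii\int_s^t\la\widetilde\Psi,\psi\ra\,\ud\tau&=\la g,\psi(t)\ra-\la\widetilde u(s),\psi(s)\ra\,.
\end{align*}
By \eqref{eq:psi} and \eqref{eq:uPsi}, the first identity shows that $e$ is bounded, and the definition of $e$ shows that it is $O((\tau-s)^{-3/2})$. Hence $|e(\tau)|\leqslant C\la\tau-s\ra^{-3/2}$. The contribution of $\psi$ to \eqref{eq:three} is therefore
\[
\ii\int_s^t\la\widetilde\Psi,\psi\ra\big(\la\psi(s),f\ra-e(\tau)\big)\ud\tau=\la g,\psi(t)\ra\la\psi(s),f\ra+O\big((t-s)^{-3/2}\big)\,.
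\]
The leading terms add up to $\la g,U(t,s)\Pi(s)f\ra$. Subtracting them from \eqref{eq:three} completes the proof.
\end{proof}

With $P=1$ and $\alpha=0$ the hypothesis is automatic. This proves the last assertion of Theorem \ref{thm:main}.

\section{Self-improvement of local decay}\label{sec:local}

For $q\in\{2,\infty\}$, let $N_q(T)$ be the supremum, over all intervals $I$ of length $T$, of the norm on $L^q(I;L^2)$ of the operator with kernel $\mathbf 1_{\{t>s\}}\,wU(t,s)P(s)w$.

\begin{prop}\label{prop:boot}
Assume {\rm(A)} and \eqref{eq:psi}. If $\liminf_{T\to\infty}T^{-1/2}N_q(T)=0$ for $q=2$ or for $q=\infty$, then \eqref{eq:disp} holds.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:split} with $\varepsilon=\frac12$. By Proposition \ref{prop:born}(i), the propagator $U^\circ$ of $H_0+V^\circ$ satisfies \eqref{eq:disp} with $P=1$. For $t\geqslant s$ set
\begin{equation}\label{eq:damp}
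U_{\rm d}(t,s):=U(t,s)\big(P(s)+e^{-(t-s)}\Pi(s)\big)\,.
\end{equation}
This is the propagator of $H_0+V-\ii\Pi$. Define $\sJ(t):L^2\to\mathcal H:=L^2\oplus\mathbb C^J$ and $\sM(t):\mathcal H\to\mathcal H$ by
\[
\sJ(t)f:=\big(wf,\la\psi_1(t),f\ra,\dots,\la\psi_J(t),f\ra\big)\,,\qquad\sM(t):=w^{-2}V^\flat(t)\oplus(-\ii)\,.
\]
Then $\sM$ is bounded and $V^\flat-\ii\Pi=\sJ^*\sM\sJ$. Let $\sL$ be the operator with kernel
\[
\sL(t,s):=\ii\,\mathbf 1_{\{t>s\}}\,\sJ(t)U_{\rm d}(t,s)\sJ(s)^*.
\]
Define $\sL^\circ$ likewise from $U^\circ$, and put $\sA:=\sL^\circ\sM$. Since $\sJ(t)^*$ maps $\mathcal H$ boundedly into $L^1\cap L^2$,
\begin{equation}\label{eq:A}
\|\sL^\circ(t,s)\|+\|\sA(t,s)\|\leqslant C\la t-s\ra^{-3/2}.
\end{equation}
The two Duhamel formulas read $\sL=\sL^\circ-\sL^\circ\sM\sL=\sL^\circ-\sL\sM\sL^\circ$. On functions vanishing in the distant past, they give
\begin{equation}\label{eq:inv}
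(1+\sA)\sL=\sL^\circ,\qquad(1-\sL\sM)(1+\sA)=1\,.
\end{equation}
Up to an error $O(e^{-(t-s)})$, the kernel $\sL(t,s)$ equals $\ii\,wU(t,s)P(s)w\oplus0$. So $\sL$ has norm at most $N_q(T)+C$ on intervals of length $T$. By Proposition \ref{prop:transfer}, it suffices to prove that $\|\sL(t,s)\|\leqslant C\la t-s\ra^{-3/2}$.

Fix $s$ and a unit vector $\xi\in\mathcal H$. Set $y(t):=\sL(t,s)\xi$ and $b(t):=\sL^\circ(t,s)\xi$. Then $y$ is bounded and $(1+\sA)y=b$. For $T\geqslant1$ and $j\in\Z$, let $I_j:=s+T[j,j+1]$ and $I_j^*:=I_{j-1}\cup I_j\cup I_{j+1}$. Let $\eta_j$ be the piecewise linear function equal to $1$ on $I_j$ and to $0$ off $I_j^*$. By \eqref{eq:inv},
\[
\eta_jy=(1-\sL\sM)\big(\eta_jb+[\sA,\eta_j]y\big)\,.
\]
The function in brackets is $(1+\sA)\eta_jy$, so it vanishes to the left of $I_j^*$. By causality, the numbers $a_j:=\|y\|_{L^q(I_j)}$ satisfy
\[
a_j\leqslant C\big(1+N_q(3T)\big)\,\big\|\eta_jb+[\sA,\eta_j]y\big\|_{L^q(I_j^*)}\,.
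\]
The kernel of the commutator is bounded by $C\la t-\tau\ra^{-3/2}\min(1,|t-\tau|/T)$. By Young's inequality, its norm from $L^q(I_k)$ to $L^q(I_j^*)$ is at most $CT^{-1/2}\la j-k\ra^{-3/2}$. With $\kappa_j:=\la j\ra^{-3/2}$ we obtain
\begin{equation}\label{eq:seq}
a\leqslant C_T\,\kappa+\delta\,\kappa*a\,,\qquad\delta:=C\big(1+N_q(3T)\big)T^{-1/2}.
\end{equation}

There is $C_0$ such that $\kappa*\kappa\leqslant C_0\kappa$ and $\|\kappa\|_{\ell^1}\leqslant C_0$. By hypothesis we can fix $T$ with $\delta C_0\leqslant\frac12$. Iterating \eqref{eq:seq} $n$ times gives $a\leqslant2C_T\kappa+2^{-n}\|a\|_{\ell^\infty}$, whence $a\leqslant2C_T\kappa$. Finally, $y=b-\sA y$ and \eqref{eq:A} give $\|y(t)\|\leqslant C\la t-s\ra^{-3/2}$, uniformly in $s$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (a). Then (d) holds because $w\in L^2$. The theorem of Keel and Tao \cite{KT}, applied to the family $U(t,0)P(0)$, gives (b) for all admissible pairs. The pair $(2,6)$ gives (c).

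Condition (d) implies $N_2(T)=o(T^{1/2})$ by Young's inequality, hence (a).

By H\"older's inequality, either of (b) and (c) implies
\[
\int_I\|wU(t,0)P(0)f\|_2^2\,\ud t\leqslant C|I|^\theta\|f\|_2^2
\]
with $\theta<\frac12$. Indeed, $\theta=0$ in case (c), and $\theta=1-2/q$ with $q<4$ in case (b). Cut an interval of length $2T$ into two halves. The off-diagonal block of the operator defining $N_2(2T)$ has the factorised kernel $(wU(t,0)P(0))(wU(s,0)P(0))^*$. Therefore $N_2(2T)\leqslant N_2(T)+CT^\theta$. Since $N_2(1)\leqslant1$, we get $N_2(2^n)\leqslant Cn2^{n\theta}$, and Proposition \ref{prop:boot} gives (a).
\end{proof}

\section{The time-periodic case}\label{sec:per}

In this Section we prove Theorem \ref{thm:per}. We identify $L^2(\R/2\pi\Z;L^2)$ with $\ell^2(\Z;L^2)$ through the expansion $\sum_ne^{-\ii nt}u_n$, and set
\[
\sK(z):=\bigoplus_{n\in\Z}vR_0(z+n)v\,,\qquad\im z\geqslant0\,.
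\]
By \eqref{eq:dom} and Theorem \ref{thm:free}(i)--(ii), $\sK(z)$ is compact and norm-continuous. A real $\lambda$ is singular exactly when $1+\sK(\lambda)v^{-2}V$ has a non-trivial kernel. In particular, the singular set is closed, and $0$ is singular for $gV$ only for a discrete set of $g$.

\begin{lem}\label{lem:floq}
Assume \eqref{eq:psi}, and suppose that $\sB(t):=v^{-1}(V(t)-\ii\Pi(t))v^{-1}$ is bounded on $L^2$, uniformly in $t$, and $2\pi$-periodic. If $1+\sK(\lambda)\sB$ is injective for every real $\lambda$, then \eqref{eq:disp} holds.
\end{lem}

\begin{proof}
By the Fredholm alternative and continuity, $(1+\sK(\lambda+\ii\epsilon)\sB)^{-1}$ is uniformly bounded for $\lambda\in[0,1]$ and small $\epsilon\geqslant0$. Let $\sG_{\rm d}$ be the Green operator of \eqref{eq:damp}. Let $F\in L^2(\R^4)$ have compact support in time, and set $y:=v\sG_{\rm d}vF$. The $L^2$-norms of $y$ over unit time intervals are bounded, and $(1+v\sG v\sB)y=v\sG vF$. Taking transforms at the points $\lambda+n+\ii\epsilon$, we find for almost every $\lambda$
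\[
\big(1+\sK(\lambda+\ii\epsilon)\sB\big)\big(\widehat y(\lambda+n+\ii\epsilon)\big)_n=\sK(\lambda+\ii\epsilon)\big(\widehat F(\lambda+n+\ii\epsilon)\big)_n\,.
\]
Plancherel's theorem gives $\|e^{-\epsilon t}y\|_{L^2(\R^4)}\leqslant C\|e^{-\epsilon t}F\|_{L^2(\R^4)}$. Letting $\epsilon\downarrow0$, we see that $v\sG_{\rm d}v$ is bounded. Hence $N_2$ is bounded, and Proposition \ref{prop:boot} applies.
\end{proof}

\subsection{The scale-invariant class}

Lemma \ref{lem:floq} with $\Pi=0$ proves sufficiency in Theorem \ref{thm:per}(i).

Conversely, if \eqref{eq:disp} holds with $P=1$, then $w\sG_Vw$ is bounded on $L^2(\R^4)$. Take $\varepsilon=\frac12$ in Lemma \ref{lem:split} and write $\sG^\circ:=\sG_{V^\circ}$. The Born series shows that $v\sG^\circ v$ is bounded. So is $v\sG_Vv$, because
\[
\sG_V=\sG^\circ-\sG^\circ V^\flat\sG^\circ+\sG^\circ V^\flat\sG_VV^\flat\sG^\circ.
\]
With $\sB=v^{-2}V$, the operator $1+v\sG v\sB$ thus has the bounded left inverse $1-v\sG_Vv\sB$. Its fibres $1+\sK(\lambda)\sB$ are then uniformly bounded below for almost every $\lambda$, and by continuity for every $\lambda$. Hence no $\lambda$ is singular.

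\subsection{Potentials with bound states}

To prove Theorem \ref{thm:per}(ii), we may assume $\beta\leqslant3$ and take $v=\la x\ra^{-\beta/2}$. The singular set is closed and $1$-periodic, so it has a positive distance $\delta$ from $\Z$.

\emph{Solutions of \eqref{eq:sing} are localised bound states.} Let $u=(u_n)$ solve \eqref{eq:sing}, and set $F:=Vu\in\ell^2(L^2_{\beta/2})$. Since $V$ is real,
\[
0=\im\la F,u\ra=-\sum_n\im\la F_n,R_0(\lambda+n)F_n\ra\,.
\]
Every term of the sum is non-negative, so all of them vanish. Theorem \ref{thm:free}(iii) gives, for $\kappa>1$,
\begin{equation}\label{eq:agmon}
\|u\|_{\ell^2(L^2_{\kappa-1})}+\|\nabla u\|_{\ell^2(L^2_{\kappa-1})}\leqslant C_{\kappa,\delta}\|u\|_{\ell^2(L^2_{\kappa-\beta})}\,.
\end{equation}
Starting from $\kappa=\beta/2$ and iterating, we find that $u$ and $\nabla u$ lie in $\ell^2(L^2_\kappa)$ for all $\kappa$. Thus $\psi(t):=\sum_ne^{-\ii(\lambda+n)t}u_n$ solves \eqref{eq:S}, and $\psi(0)$ is an eigenvector of $U(2\pi,0)$.

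Both $\la x\ra^2\psi$ and $(\ii\partial_t-H_0)\la x\ra^2\psi$ belong to $L^2_{\rm loc}(\R;L^2)$. Therefore $\la x\ra^2\psi$ is continuous in $L^2$, with periodic norm. In particular $\|\psi(t)\|_1$ and $\|v^{-1}\psi(t)\|_2$ are bounded. The last assertion of Theorem \ref{thm:main} gives $\|\psi(t)\|_\infty\leqslant C\|\psi(t-1)\|_1$. So $\psi$ satisfies \eqref{eq:psi}.

\emph{Every eigenvector arises in this way.} An eigenvector of $U(2\pi,0)$ yields $\lambda\in\R$ and $u\in\ell^2(L^2)$ with $(H_0-E)u_n=-(Vu)_n$, where $E=\lambda+n$. Then
\[
-R_0(E+\ii\epsilon)(Vu)_n=u_n+\ii\epsilon R_0(E+\ii\epsilon)u_n\longrightarrow u_n\qquad(\epsilon\downarrow0)\,,
\]
because $H_0$ has no eigenvalues. This is \eqref{eq:sing}.

\emph{The eigenvectors span a finite-dimensional space.} Otherwise there is an orthonormal sequence $u^j$ in $\ell^2(L^2)$ of solutions of \eqref{eq:sing}, with $\lambda_j$ converging in $[0,1]$. It tends weakly to zero. By compactness and continuity of $\sK$, $vu^j=-\sK(\lambda_j)v^{-1}Vu^j$ tends to zero in norm. This contradicts \eqref{eq:agmon} with $\kappa=\beta/2$.

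\emph{Conclusion.} Let $\psi_1,\dots,\psi_J$ correspond to an orthonormal basis of eigenvectors. Then $\sB$ in Lemma \ref{lem:floq} is bounded and periodic. Suppose that $(1+\sK(\lambda)\sB)vu=0$, and set $F:=Vu-\ii\Pi u$. Then $u_n=-R_0(\lambda+n)F_n$, and
\[
\|\Pi u\|^2=\im\la F,u\ra=-\sum_n\im\la F_n,R_0(\lambda+n)F_n\ra\leqslant0\,.
\]
Hence $\Pi u=0$ and $u$ solves \eqref{eq:sing}. By the first step, $u=\Pi u=0$. Lemma \ref{lem:floq} now gives \eqref{eq:disp}, which completes the proof of Theorem \ref{thm:per}.

\section{The case of general time dependence}\label{sec:gen}

Here we prove Theorem \ref{thm:gen}. Throughout this Section $P=1$.

\subsection{Absence of trapped states}

Set $\sB:=w^{-2}V$, $\sA:=w\sG w\sB$, and $\sL:=w\sG_Vw$. As in \eqref{eq:inv},
\[
(1+\sA)\sL=w\sG w\,,\qquad(1-\sL\sB)(1+\sA)=1\,.
\]
For $t>0$ the operator $we^{-\ii tH_0}w$ is Hilbert--Schmidt and continuous in $t$, and its norm is $O(\la t\ra^{-3/2})$. It is thus a Bochner integrable function of $t$ with values in the compact operators. Consequently, the functions $\sA y$ with $\|y\|_{L^\infty(\R;L^2)}\leqslant1$ are uniformly equicontinuous and take values in a fixed compact subset of $L^2$.

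A subscript $n$ will refer to the potential $V(\cdot+t_n)$, and a subscript $*$ to its limit $V_*$. Since $V$ is Lipschitz in $t$, every sequence $(t_n)$ has a subsequence along which such a limit exists.

Suppose that there are no trapped states. We claim that $1+\sA$ is bounded below on $L^\infty(\R;L^2)$. If not, after suitable time translations we find $y_n$ with
\[
\|y_n\|_{L^\infty}=1\,,\qquad\|y_n+\sA_ny_n\|_{L^\infty}\to0\,,\qquad\|(\sA_ny_n)(0)\|_2\geqslant\tfrac12\,.
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $(y_n)$ converges locally uniformly to a bounded continuous $y\neq0$. Along a further subsequence, $\sB_n(\tau)y_n(\tau)\to\sB_*(\tau)y(\tau)$ weakly for almost every $\tau$. Dominated convergence gives $y+\sA_*y=0$, so $w^{-1}y$ is a trapped state. This contradiction proves the claim.

If $F$ is bounded in $L^2$ and compactly supported in time, then $\sL F$ is bounded, by unitarity. The claim gives $\|\sL F\|_{L^\infty}\leqslant C\|w\sG wF\|_{L^\infty}\leqslant C\|F\|_{L^\infty}$. Thus $N_\infty$ is bounded, and Proposition \ref{prop:boot} gives \eqref{eq:disp}.

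Conversely, assume \eqref{eq:disp}, and let $y$ be bounded with $y+\sA_*y=0$. The kernels of $\sL_n$ are $O(\la t-s\ra^{-3/2})$, uniformly in $n$. The identity $(1-\sL_n\sB_n)(1+\sA_n)=1$ therefore extends to bounded functions, and
\[
y=(1-\sL_n\sB_n)(\sA_n-\sA_*)y\,.
\]
By compactness of $we^{-\ii tH_0}w$, the functions $(\sA_n-\sA_*)y$ tend to zero in $L^2$, boundedly and pointwise in $t$. Dominated convergence gives $y=0$. This proves (i).

\subsection{Repulsive potentials}

We use a Morawetz identity \cite{LS}. Let $a_\rho:=(\rho^2+|x|^2)^{1/2}$, so that $D^2a_\rho\geqslant\rho^2a_\rho^{-3}$ and $-\Delta^2a_\rho=15\rho^4a_\rho^{-7}$. The function
\[
a(x):=\int_1^\infty(a_\rho(x)-\rho)\,\rho^{2-2\gamma}\,\ud\rho
\]
is radially increasing and has bounded derivatives of orders one to four. Keeping only $\rho\in[\la x\ra,2\la x\ra]$ shows that $D^2a\geqslant cw^2$ and $-\Delta^2a\geqslant cw^2$.

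On a bounded interval $I$, let $u\in C(I;H^1)$ solve $\ii\partial_tu=(H_0+V)u+F$ with zero initial datum. Set
\[
Y^2:=\int_I\!\int w^2\big(|u|^2+|\nabla u|^2\big)\,,\qquad D^2:=\int_I\!\int w^{-2}\big(|F|^2+|\nabla F|^2\big)\,.
\]
Such a solution exists whenever $D<\infty$, because $V$ is a bounded multiplier on $H^1$. The equations for $u$ and $\nabla u$ give
\[
\sup_I\|u\|_2^2\leqslant2DY\,,\qquad\sup_I\|\nabla u\|_2^2\leqslant C(Y^2+DY)\,.
\]
The Morawetz identity reads
\begin{align*}
\frac{\ud}{\ud t}\im\int\overline u\,\nabla a\cdot\nabla u={}&\int\Big(2D^2a(\nabla u,\nabla\overline u)-\tfrac12(\Delta^2a)|u|^2-(\nabla a\cdot\nabla V)|u|^2\Big)\\
&+O\Big(\int|F|\,(|u|+|\nabla u|)\Big)\,.
\end{align*}
Since $\nabla a\cdot\nabla V\leqslant0$, integration over $I$ yields
\[
Y^2\leqslant C(DY)^{1/2}(Y^2+DY)^{1/2}+CDY\,.
\]
Hence $Y\leqslant CD$, with $C$ independent of $I$.

Apply this to $F=V\sG wF_0$, where $F_0\in L^2(I;L^2)$. Theorem \ref{thm:free}(ii) and Plancherel's theorem give $D\leqslant C\|F_0\|_{L^2(I;L^2)}$. Since $\sG_V=\sG-\sG_VV\sG$, it follows that $N_2$ is bounded. Proposition \ref{prop:boot} gives (ii).

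\section{Unboundedness of the wave operators in $L^p(\R^3)$, $p\neq2$}\label{sec:wave}

We conclude with the proof of Theorem \ref{thm:wave}. The wave operators exist by Cook's method. By periodicity, $S:=\Omega_+^*\Omega_-$ commutes with $e^{-2\pi\ii H_0}$, hence with every bounded $1$-periodic Borel function of $H_0$.

\subsection{$L^p$-boundedness excludes inelastic scattering}

Let $I\subset(0,\infty)\setminus\Z$ be a compact interval, and let $n\neq0$ be an integer with $I+n\subset(0,\infty)$. Let $f$ and $g$ have smooth spatial Fourier transforms, supported in $\{|\xi|^2\in I\}$ and $\{|\xi|^2\in I+n\}$ respectively. Let $\vartheta$ be a real $1$-periodic function that equals either $\sqrt E$ or $\sqrt{E+n}$ for $E\in I$. Set
\[
f_R:=e^{-\ii R\vartheta(H_0)}f\,,\qquad g_R:=e^{-\ii R\vartheta(H_0)}g\,.
\]
Then $\la g,Sf\ra=\la\Omega_+g_R,\Omega_-f_R\ra$ for all $R\in\R$.

Let $t\geqslant0$ and $R\geqslant1$. Since $\vartheta'>0$ on $I+n$, the phase of $e^{-\ii tH_0}g_R$ is non-stationary for $|x|\leqslant c(t+R)$. Therefore
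\[
\|(\Omega_+-1)g_R\|_2\leqslant\int_0^\infty\|V(t)e^{-\ii tH_0}g_R\|_2\,\ud t\leqslant CR^{1-\beta}.
\]
In the same way $(\Omega_--1)f_R\to0$ as $R\to-\infty$. Hence
\begin{equation}\label{eq:Slim}
\la g,Sf\ra=\lim_{R\to+\infty}\la g_R,\Omega_-f_R\ra=\lim_{R\to-\infty}\la\Omega_+g_R,f_R\ra\,.
\end{equation}

One of $f_R,g_R$ evolves with the phase $|\xi|$, and the choice of $\vartheta$ decides which. That function is a spherical shell of unit thickness, with $L^1$-norm $O(|R|)$. The other evolves with the phase $(|\xi|^2\pm n)^{1/2}$, whose Hessian is non-degenerate because $n\neq0$. Its $L^\infty$-norm is $O(|R|^{-3/2})$. Let $r:=\min(p,p')<2$. Interpolating with $L^2$, the $L^r$-norm of the first function times the $L^{r'}$-norm of the second is
\[
O\big(|R|^{(\frac2r-1)-\frac32(\frac2r-1)}\big)=o(1)\,.
\]
If either wave operator is bounded in $L^p$, then \eqref{eq:Slim} with the appropriate $\vartheta$ gives $\la g,Sf\ra=0$.

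The function $Sf$ has energies in $I+\Z$, so it must have energies in $I$. Since $I$ and $f$ are arbitrary, $S$ commutes with $e^{-\ii\tau H_0}$ for every $\tau\in\R$.

\subsection{Elastic scattering forces a static potential}

The scattering operator of $V(\cdot+\tau)$ is $e^{-\ii\tau H_0}Se^{\ii\tau H_0}$, which we have shown to equal $S$. It therefore suffices to prove that $S$ determines $V(0,\cdot)$. This follows from the high-velocity method of Enss and Weder \cite{EW}.

Let $f,g$ have Fourier transforms in $C_0^\infty$. For $\omega\in\mathbb S^2$ and large $k$, set $f^k:=e^{\ii k\omega\cdot x}f$ and $g^k:=e^{\ii k\omega\cdot x}g$. Non-stationary phase gives $\|V(t)e^{-\ii tH_0}f^k\|_2\leqslant C\la kt\ra^{-\beta}$, and likewise for $g^k$. Hence $\|U(t,0)\Omega_-f^k-e^{-\ii tH_0}f^k\|_2=O(k^{-1})$, uniformly in $t$. By Galilean covariance,
\begin{align*}
\la g^k,(S-1)f^k\ra&=-\ii\int_\R\la e^{-\ii tH_0}g^k,V(t)U(t,0)\Omega_-f^k\ra\,\ud t\\
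&=-\ii\int_\R\la e^{-\ii tH_0}g,V(t,\cdot+2kt\omega)e^{-\ii tH_0}f\ra\,\ud t+O(k^{-2})\,.
\end{align*}
Substitute $\rho=2kt$. Since $V$ is continuous in $t$, dominated convergence gives
\[
\lim_{k\to\infty}2\ii k\,\la g^k,(S-1)f^k\ra=\int_\R\la g,V(0,\cdot+\rho\omega)f\ra\,\ud\rho\,.
\]
Thus $S$ determines the X-ray transform of $V(0,\cdot)$, and so that of each of its mollifications. These are continuous and, as $\beta>2$, integrable on every plane. Injectivity of the planar Radon transform shows that $S$ determines $V(0,\cdot)$. Hence $V(\tau,\cdot)=V(0,\cdot)$ for every $\tau$, and Theorem \ref{thm:wave} is proved.

\end{document}
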